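\documentclass[12pt]{article}
\usepackage[a4paper,text={6.5in,9.5in},centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\HP}{\mathbf{H}}
\renewcommand{\H}{\mathcal{H}^1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\title{Regularity of quasistatic brittle fractures\\ in antiplane elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

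\begin{document}
\maketitle

\begin{abstract}
We prove that the cracks produced by the Francfort--Marigo model in two-dimensional antiplane shear are, inside the body and at all times, locally finite networks of Lipschitz arcs. Apart from jumps in time, they grow only at tips which satisfy Griffith's criterion. The result covers every evolution obtained by time discretization, with no assumption on the topology or on the path of the crack. It is the counterpart, for irreversible crack growth, of the recently solved Mumford--Shah conjecture.
\end{abstract}

\section{Introduction}

In the variational theory of Francfort and Marigo \cite{FM}, a crack responds to a slowly varying load by minimizing the sum of an elastic energy and a surface energy. The number of its pieces, its path and its speed are all left to the minimization. The classical theory of Griffith takes for granted that the crack consists of finitely many arcs, and states that a tip advances only when its energy release rate reaches a critical value. Our purpose is to derive the second picture from the first, in the case of antiplane shear.

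Let $\Omega\subset\Omega'\subset\R^2$ be bounded Lipschitz open sets. The set $\Omega$ is the cross-section of the body, and a displacement is prescribed on $\partial\Omega\cap\Omega'$. It is given by a function $g\in W^{1,1}([0,T];H^1(\Omega'))$ with $\abs{g}\le M$. We let $\mathcal A(t)$ be the set of all $w\in SBV(\Omega')$ such that $w=g(t)$ a.e.\ outside $\Omega$. As usual, $J_w$ is the jump set of $w$ and $\nabla w$ is the absolutely continuous part of its derivative \cite{AFP}.

\begin{definition*}
A \emph{quasistatic evolution} is a family $(u(t),\Gamma(t))_{t\in[0,T]}$, where $u(t)\in\mathcal A(t)$, $\abs{u(t)}\le M$, and $\Gamma(t)$ is a non-decreasing family of rectifiable sets with $\H(J_{u(t)}\setminus\Gamma(t))=0$, such that
\[
E(t):=\int_\Omega\abs{\nabla u(t)}^2\dd x+\H(\Gamma(t))\le\int_\Omega\abs{\nabla w}^2\dd x+\H(\Gamma(t)\cup J_w)\qquad\forall w\in\mathcal A(t)
\]
and
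\[
E(t)=E(0)+2\int_0^t\int_\Omega\nabla u(s)\cdot\nabla\dot g(s)\dd x\dd s.
\]
At $t=0$, the inequality is required with $J_w$ in place of $\Gamma(0)\cup J_w$.
\end{definition*}

Such evolutions are built by time discretization. Given $0=t_0<\dots<t_J=T$, set $\Gamma_{-1}=\emptyset$, let $u_j\in\mathcal A(t_j)$ be a minimizer, with $\abs{u_j}\le M$, of
\begin{equation}\label{eq_scheme}
\int_\Omega\abs{\nabla w}^2\dd x+\H(J_w\setminus\Gamma_{j-1}),
\end{equation}
and set $\Gamma_j=\Gamma_{j-1}\cup J_{u_j}$. For a sequence of subdivisions with vanishing step, let $(u_n(t),\Gamma_n(t))$ be the piecewise constant interpolations. The lengths $\H(\Gamma_n(T))$ are bounded by a constant $L_0$ which depends only on the data. We call a quasistatic evolution \emph{approximable} if, for some such sequence and for all $t$ in a dense subset of $[0,T]$,
\begin{equation}\label{eq_approx}
\nabla u_n(t)\to\nabla u(t)\ \text{ in }L^2(\Omega)\qquad\text{and}\qquad \H|_{\Gamma_n(t)}\rightharpoonup\H|_{\Gamma(t)}\ \text{ as measures on }\R^2.
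\end{equation}
The existence theorem of Francfort and Larsen \cite{FL} produces approximable evolutions: along nested subdivisions, every sequence of discrete solutions has a subsequence satisfying \eqref{eq_approx}. (The second convergence combines the lower semicontinuity of length in open sets with the convergence of total lengths; see also \cite{DFT}.)

Write $\Gamma(t-)$ and $\Gamma(t+)$ for the one-sided limits, with $\Gamma(0-)=\emptyset$. We say that $t$ is a \emph{jump time} if $\H(\Gamma(t+)\setminus\Gamma(t-))>0$; there are at most countably many. We denote by $K(t)$ and $K(t-)$ the supports in $\Omega$ of $\H|_{\Gamma(t+)}$ and $\H|_{\Gamma(t-)}$.

\begin{theorem}[Structure of quasistatic cracks]\label{thm_structure}
Let $(u,\Gamma)$ be an approximable quasistatic evolution and let $t\in[0,T)$. Then $K(t)$ coincides with $\Gamma(t+)\cap\Omega$ up to a negligible set. Every $x\in K(t)$ has a neighborhood in which $K(t)$ is the union of at most four Lipschitz graphs starting from $x$. The tangent to each of them has a limit at $x$, and these limit directions make angles of at least $\pi/2$ with each other.

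Moreover, there is either one arc, or two arcs with opposite directions, unless $x$ belongs to the closure of $K(s)\setminus K(s-)$ for some jump time $s\le t$.
\end{theorem}

In particular, the components, endpoints and branch points of the crack are locally finite, and the fragments of the body have no cusps. We say that the crack \emph{grows at} $(x,t)$ if $K(t-\eta)$ and $K(t+\eta)$ differ in $B(x,\eta)$ for all small $\eta>0$.

\begin{theorem}[Griffith's criterion]\label{thm_griffith}
Let $(u,\Gamma)$ be an approximable quasistatic evolution and assume that $t\in(0,T)$ is not a jump time. For all $x\in K(t)$, the limit
\[
G(x,t):=\lim_{r\to0}\frac1r\int_{B(x,r)}\abs{\nabla u(t)}^2\dd y
\]
exists and $G(x,t)\le1$. If the crack grows at $(x,t)$, then $G(x,t)=1$ and, in suitable orthonormal coordinates centered at $x$,
\begin{equation}\label{eq_graph}
K(t)\cap B(x,r_0)=\{(s,f(s)):s\le0\}\cap B(x,r_0),\qquad f(0)=0,\quad\abs{f'(s)}\le C\abs{s/r_0}^\alpha\ \text{a.e.}
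\end{equation}
Here $f$ is Lipschitz, $C$ and $\alpha>0$ are universal, and $r_0>0$ depends only on $M$, $L_0$ and a lower bound for $\dist(x,\partial\Omega)$.
\end{theorem}

At an endpoint, $G$ is the energy release rate in Irwin's form: the blow-up limits of $u(t)$ are $\pm\sqrt{2G\rho/\pi}\sin(\theta/2)$ in polar coordinates.

\begin{corollary}[Smooth crack paths]\label{cor_paths}
If $(t_1,t_2]\subset(0,T)$ contains no jump time, then $K(t_2)\setminus K(t_1)$ is a one-dimensional $C^{1,\alpha}$ manifold with boundary.
\end{corollary}

Let us compare with what is known. The regularity theory of fractures has mostly been concerned with \emph{static} minimizers. Their cracks are closed \cite{DCL} and uniformly rectifiable \cite{DS}, and Labourie \cite{Lab} has extended the latter property to quasiminimizers in linear elasticity, in all dimensions. In the planar scalar case, Bonnet \cite{Bonnet} described the isolated components of the crack. The Mumford--Shah conjecture, which asserts that the whole crack is a locally finite network, was proved in 2026 by Deangelis \cite{Dea}; see also \cite{OAI}. For connected cracks in plane elasticity, see \cite{LLN}.

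These results describe the first step of \eqref{eq_scheme}. They all compare the crack with competitors that erase a part of it, and irreversibility forbids this. A quasistatic crack need not be a quasiminimizer, and even an upper density bound is not available. Babadjian and Giacomini \cite{BG} obtained a lower density bound, uniform in the time step, and deduced that the crack is essentially closed. To our knowledge, this was the only regularity property known without a priori assumptions. Dal Maso and Toader \cite{DT} impose a bound on the number of components, and derive Griffith's criterion when the crack is assumed to follow finitely many smooth arcs. The studies of initiation \cite{CGP}, kinking \cite{CFM} and stress intensity factors \cite{CL} also rely on assumptions of connectedness or regularity.

Our main contribution is a description of the discrete cracks near their tips which is uniform in the time step. We first show that no step can create a small isolated piece (Proposition \ref{prop_isolated}). The idea of translating such a piece and looking at the second variation comes from \cite{Dea}. In our situation the piece may be surrounded by an old crack about which nothing is known, so we cannot use the classification of global minimizers. We let the M\"obius group act on the piece instead, and obtain an explicit instability which does not depend on the old crack.

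We then observe that a tip is subject to two opposite constraints. The monotonicity formula of Carleman, a close relative of Bonnet's, prevents the stress intensity from decreasing at larger scales, while stability prevents it from exceeding the critical value. This forces the crack to be flat behind the tip (Proposition \ref{prop_flat}), and Bieberbach's inequality gives a rate (Proposition \ref{prop_rate}). An induction on the history of the crack shows that each increment starts exactly from the previous tip (Proposition \ref{prop_tips}). The theorems follow by passing to the limit.

The results are interior ones. We do not treat plane elasticity, nor evolutions which are not approximable, and we do not exclude that corners accumulate when jump times do.

\section{Definitions}

We identify $\R^2$ with $\C$. The letters $C$ and $c$ stand for positive universal constants. We use freely that a continuum of finite length is locally connected and arcwise connected, and that a bounded function which is $H^1$ outside a closed set of finite length belongs to $SBV$.

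\medskip\noindent{\bf Relative minimizers.}
A \emph{competitor} of $u\in SBV(\Omega)$ is a function $w\in SBV(\Omega)$ which agrees with $u$ outside a compact subset of $\Omega$.

\begin{definition}
Let $H\subset K$ be relatively closed subsets of $\Omega$ of finite length, and assume that $N:=K\setminus H$ has positive length in every ball centered on $N$. Let $u\in SBV(\Omega)$ be bounded, with $\nabla u\in L^2$ and $\H(J_u\setminus K)=0$. We say that $(u,K)$ is a \emph{minimizer relative to $H$} if, for all competitors $w$,
\begin{equation}\label{eq_min}
\int_\Omega\abs{\nabla u}^2\dd x+\H(N\setminus J_w)\le\int_\Omega\abs{\nabla w}^2\dd x+\H(J_w\setminus K).
\end{equation}
We say that $(u,K)$ is \emph{stable} if it is a minimizer relative to $K$.
\end{definition}

We think of $H$ as the old crack and of $N$ as the new one. The definition is invariant under the rescaling $u\mapsto r^{-1/2}u(x+r\,\cdot)$, and relative minimizers are stable. Taking $w=u+\lambda\varphi$ and optimizing in $\lambda$ gives
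\begin{equation}\label{eq_stable}
\Bigl(\int_\Omega\nabla u\cdot\nabla\varphi\dd x\Bigr)^2\le\H(J_\varphi\setminus K)\int_\Omega\abs{\nabla\varphi}^2\dd x
\end{equation}
for all $\varphi\in SBV(\Omega)$ with compact support and $\nabla\varphi\in L^2$. In particular, the field $\nabla u$ is divergence free in $\Omega$. Replacing $u$ by $0$ in a ball $B(x,r)\subset\subset\Omega$ gives
\begin{equation}\label{eq_upper}
\int_{B(x,r)}\abs{\nabla u}^2\dd y+\H(N\cap B(x,r))\le2\pi r.
\end{equation}

\medskip\noindent{\bf Discrete evolutions.}
A \emph{discrete evolution} is a finite sequence $(u_j,K_j)_{0\le j\le J}$ such that $(u_j,K_j)$ is a minimizer relative to $K_{j-1}$, with $K_{-1}=\emptyset$. We write $N_j=K_j\setminus K_{j-1}$. The scheme \eqref{eq_scheme} yields a discrete evolution with $K_j=\Gamma_j\cap\Omega$ up to a negligible set. Indeed, once $K_{j-1}$ is defined, $u_j$ is a local minimizer of the Mumford--Shah functional in the open set $\Omega\setminus K_{j-1}$. By \cite{DCL}, its jump set there is equivalent to the support $N_j$ of $\H|_{J_{u_j}}$.

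\medskip\noindent{\bf The conjugate function.}
Let $(u,K)$ be stable and assume $B(0,10)\subset\Omega$. In this ball, there is an $H^1$ function $v$ such that $\nabla v=(\partial_2u,-\partial_1u)$, and $v+iu$ is holomorphic outside $K$. By \eqref{eq_upper} and Morrey's lemma,
\begin{equation}\label{eq_holder}
\abs{v(y)-v(z)}\le C\abs{y-z}^{1/2}\qquad\text{for }y,z\in\overline B(0,3).
\end{equation}
Moreover, $v$ is constant on each connected subset of $K\cap\overline B(0,3)$; see \cite[Theorem 4.2]{DT}. We use the scale invariant quantities
\[
\omega(x,r)=\frac1r\int_{B(x,r)}\abs{\nabla u}^2\dd y,\qquad\Theta(x,r)=\frac1{2r}\int_0^{2\pi}\abs{v(x+re^{i\theta})-v(x)}^2\dd\theta.
\]
The \emph{cracktip} in the unit direction $e$ is given by $V_e+iU_e=\sqrt{2z/(\pi e)}$. Its crack is the half-line $-\R_+e=\{V_e=0\}$, and it has $\omega(0,r)=\Theta(0,r)=1$.

\medskip\noindent{\bf Tips.}
A relative minimizer is a Mumford--Shah minimizer in $\Omega\setminus H$, so the static theory applies there.

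\begin{theorem}[Static regularity]\label{thm_static}
Near each of its points $x$, the set $N$ is a $C^1$ arc through $x$, or three $C^1$ arcs meeting at $x$ with angles $2\pi/3$, or an arc ending at $x$ with H\"older continuous tangent. In the last case, if $e$ is the tangent at $x$ pointing away from the arc, then
\[
v(x+z)-v(x)=\pm V_e(z)+o(\abs z^{1/2}).
\]
\end{theorem}

This is the Mumford--Shah conjecture \cite{Dea}. By Corollary \ref{cor_anchored}, we shall only need it when $N$ is locally connected, in which case it is due to Bonnet \cite{Bonnet}, with \cite{AM,DFG} for the endpoint; see also \cite{David,DF}. In the last case we call $x$ a \emph{tip} and write $e(x)=e$. Thus a tip always belongs to the new crack. A \emph{regular arc} is an open arc contained in $N$ with no triple junction. The theorem gives no information at points of $H$.

\medskip\noindent{\bf Extending a crack.}
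Let $\HP=\{\Re\zeta>0\}$. Fix a smooth cut-off $\chi_0$, equal to $1$ on $B(0,1/4)$ and supported in $B(0,1/2)$. For $0<s<1/8$, set
\[
\varphi_s(\zeta)=\chi_0(\zeta)\Im\bigl(\sqrt{\zeta^2-s^2}-\zeta\bigr),\qquad\zeta\in\HP\setminus[0,s].
\]
Its jump at $\sigma\in(0,s)$ is $2\sqrt{s^2-\sigma^2}$, and $\partial_2\varphi_s=-1$ on both sides. Let $U$ be harmonic in $B(0,1)$ and even in $\Re\zeta$, with $\partial_2U=a+O(\abs\zeta)$. Integration by parts gives the classical formulas
\begin{equation}\label{eq_irwin}
\int_\HP\abs{\nabla\varphi_s}^2=\frac{\pi s^2}2+O(s^4),\qquad\int_\HP\nabla U\cdot\nabla\varphi_s=-\bigl(a+O(s)\bigr)\frac{\pi s^2}2.
\end{equation}

\section{No isolated pieces}

\begin{proposition}\label{prop_isolated}
There exists a universal $c_1\in(0,1/10)$ with the following property. Let $(u,K)$ be a minimizer relative to $H$, with $\overline B(0,1)\subset\Omega$ and $\abs u\le M$, where $M\ge1$. Set $\ell=c_1M^{-2}$. Then no nonempty compact set $S\subset N\cap B(0,\ell)$ is relatively open in $K$.
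\end{proposition}

\begin{proof}
Assume that $S$ is such a set. Its length $L$ satisfies $0<L\le2\pi\ell$. Let $\mu=[u]\nu\,\H|_S$ be the jump part of $Du$ on $S$, seen as a complex measure. For a real affine function $\phi$, consider the double layer potential
\[
w_\phi(z)=\frac1{2\pi}\Re\int\frac{\phi(\zeta)}{z-\zeta}\dd\mu(\zeta),\qquad\text{so that}\qquad\Delta w_\phi=\operatorname{div}(\phi\mu).
\]
If $f\in SBV(\R^2)$ has compact support, jump part $\phi\mu$ and $\nabla f\in L^2$, then $f-w_\phi$ is the Newtonian potential of the divergence of the field $\nabla f$. An example is $f=\phi\eta u$, where $\eta\in C_c^\infty(B(0,1/2))$ equals $1$ near $S$ and vanishes near $K\setminus S$. Therefore $w_\phi\in SBV_{\rm loc}(\R^2)$ has jump part $\phi\mu$, and $\nabla w_\phi$ is the $L^2$ projection of any such $\nabla f$ onto divergence free fields.

Set $w=w_1$ and $A=\int_{\R^2}\abs{\nabla w}^2$. By \eqref{eq_upper},
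\[
\int_{B(0,2\ell)}w^2\le CM^2\int_S\int_S\log\frac{8\ell}{\abs{y-z}}\dd\H(y)\dd\H(z)\le CM^2L\ell.
\]
Taking for $f$ the product of $x_kw$ by a cut-off function at scale $\ell$, we find
\begin{equation}\label{eq_wx}
\int_{\R^2}\abs{\nabla w_{x_k}}^2\le C\ell^2A+CM^2L\ell,\qquad k=1,2.
\end{equation}
The function $h=u-w$ has no jump on $S$, and $\nabla h$ is divergence free in $\Omega$. Hence $h$ is harmonic in $\Omega\setminus(K\setminus S)$, and $F=\partial_1h-i\partial_2h$ is holomorphic there.

We now define a family of competitors, depending on eight small real parameters $\lambda$, $a_1$, $a_2$, $t$, $b=b_1+ib_2$ and $d=d_1+id_2$. Set
\[
\phi(x)=1+\lambda+a_1x_1+a_2x_2,\qquad\Phi(z)=b+\frac{(1+t)z}{1-dz},\qquad w_{\phi,\Phi}(z)=\frac1{2\pi}\Re\int\frac{\phi(\zeta)\Phi'(\zeta)}{z-\Phi(\zeta)}\dd\mu(\zeta).
\]
Since
\[
\frac{\Phi'(\zeta)}{\Phi(z)-\Phi(\zeta)}=\frac1{z-\zeta}-\frac d{1-d\zeta},
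\]
the function $w_{\phi,\Phi}\circ\Phi-w_\phi$ is constant. Thus $w_{\phi,\Phi}$ has the same Dirichlet integral as $w_\phi$, and its jump part is the image of $\phi\Phi'\mu$ under $\Phi$. Let $\psi=w_{\phi,\Phi}-w$, and let $\chi\in C_c^\infty(B(0,1))$ equal $1$ on $B(0,1/2)$. Our competitor is $u+\chi\psi$, whose jump set lies in $(K\setminus S)\cup\Phi(S)$.

Let us compute its energy. As $(\chi-\eta)\psi$ is smooth and $h$ is harmonic near the support of $\eta$,
\[
\int\nabla h\cdot\nabla(\chi\psi)\dd x=\int\nabla h\cdot\nabla(\eta\psi)\dd x=-\Re\int\bigl(\phi\,(F\circ\Phi)\,\Phi'-F\bigr)\dd\mu.
\]
As $(1-\chi)\psi$ is smooth with a square integrable gradient, $\int\nabla w\cdot\nabla(\chi\psi)=\int\nabla w\cdot\nabla\psi$. It follows from \eqref{eq_min} that the smooth function of the parameters
\[
\mathcal E=\int_{\R^2}\abs{\nabla w_\phi}^2\dd x-2\Re\int\phi\,(F\circ\Phi)\,\Phi'\dd\mu+\int_S\abs{\Phi'}\dd\H+\int_{\R^2}\bigl(\abs{\nabla(\chi\psi)}^2-\abs{\nabla\psi}^2\bigr)\dd x
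\]
has a local minimum at the origin.

The last term is a quadratic form in the restriction of $\psi$ to $\{\abs z\ge1/2\}$. There, the first derivatives of $\psi$ with respect to the parameters are bounded by $CML\abs z^{-1}$, and their gradients by $CML\abs z^{-2}$. This term therefore contributes nothing to the gradient of $\mathcal E$ at the origin, and $O(M^2L^2)$ to each entry of its Hessian $q$. The conditions $\partial_\lambda\mathcal E=\partial_t\mathcal E=0$ read
\begin{equation}\label{eq_first}
\Re\int F\dd\mu=A,\qquad2\Re\int(F+zF')\dd\mu=L.
\end{equation}
The expression $(F\circ\Phi)\Phi'$ is holomorphic in $b$ and in $d$. At the origin, it satisfies
\[
\partial_t^2\bigl[(F\circ\Phi)\Phi'\bigr]=z^2F''+2zF'=\partial_b\partial_d\bigl[(F\circ\Phi)\Phi'\bigr].
\]
Also, $\abs{\Phi'}=(1+t)\abs{1-dz}^{-2}$. Writing $\approx$ for equality up to $O(M^2L^2)$ and using \eqref{eq_first}, we obtain
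\begin{gather*}
q_{b_1b_1}+q_{b_2b_2}\approx0,\qquad q_{d_1d_1}+q_{d_2d_2}\approx4\int_S\abs z^2\dd\H,\qquad q_{tt}\approx q_{b_1d_1},\\
q_{\lambda\lambda}\approx2A,\qquad q_{\lambda t}\approx-L,\qquad q_{a_ka_k}\approx2\int\abs{\nabla w_{x_k}}^2,\\
q_{a_1b_1}+q_{a_2b_2}\approx-2\Re\int zF'\dd\mu=2A-L.
\end{gather*}

The matrix $q$ is nonnegative. Hence $q_{b_kb_k}\le CM^2L^2$, and we can apply the Cauchy--Schwarz inequality three times. First, by \eqref{eq_wx},
\[
\abs{2A-L}\le CML\bigl(\ell\sqrt A+M\sqrt{L\ell}\bigr)\le CM^2\ell\,(A+L).
\]
If $c_1=M^2\ell$ is small, this gives $A\le L$ and $q_{\lambda\lambda}\le3L$. Next,
\[
q_{tt}\le CML\bigl(\ell\sqrt L+ML\bigr)\le Cc_1L.
\]
Finally, $L^2/4\le q_{\lambda t}^2\le q_{\lambda\lambda}q_{tt}\le Cc_1L^2$, which is false for $c_1$ small.
\end{proof}

\begin{corollary}\label{cor_anchored}
Let $\overline B(x,R_0)\subset\Omega$ and $R=c_1R_0\min(1,R_0M^{-2})/4$. For every discrete evolution with $\abs{u_j}\le M$ and every $i$, each component of $K_i\cap\overline B(x,3R)$ meets $\partial B(x,3R)$.
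\end{corollary}

\begin{proof}
Let $X$ be a component which misses the circle, and let $j$ be the first index such that $K_j$ meets $X$. A component of a compact set is the intersection of its relatively open and closed neighborhoods. So $X$ has such a neighborhood $X'$ in $K_i\cap\overline B(x,3R)$ which is contained in $B(x,3R)\setminus K_{j-1}$. After rescaling $B(x,R_0)$ to the unit ball, the set $S=X'\cap K_j$ contradicts Proposition \ref{prop_isolated}.
\end{proof}

From now on, we work in the coordinates where $B(x,R)$ is the unit ball. We say that a closed set $X$ is \emph{anchored} if each component of $X\cap\overline B(0,3)$ meets $\partial B(0,3)$. Two points are \emph{linked in $X$} if they belong to the same component of $X\cap\overline B(0,3)$. In Sections \ref{section_flat} to \ref{section_tips}, we assume that
\[
B(0,10)\subset\Omega,\quad\text{and all the sets $H$, $K$, $K_j$ are anchored and have length at most $m$,}
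\]
where $m$ is an integer. In particular, at most $m$ components of $K\cap\overline B(0,3)$ meet $B(0,2)$. If $x\in K\cap B(0,2)$, then $K$ meets every circle $\partial B(x,r)$ with $r\le1$.

A step $j$ of a discrete evolution is \emph{merging} if two points of $K_{j-1}\cap B(0,2)$ are linked in $K_j$ but not in $K_{j-1}$. We observe that
\begin{equation}\label{eq_merging}
\text{there are at most $m$ merging steps.}
\end{equation}
Indeed, some circle $\partial B(0,\rho)$ with $2<\rho<3$ meets $K_J$ in at most $m$ points, and each merging step strictly coarsens the relation ``equal or linked in $K_j$'' between these points.

\section{Flatness behind a tip}\label{section_flat}

\begin{lemma}\label{lem_flux}
Let $(u,K)$ be stable, $x\in B(0,1)$ and $\rho\le1/2$. For all $y,y'\in K\cap\overline B(x,\rho)$,
\[
\abs{v(y)-v(y')}^2\le\frac{4\pi\rho}{\log(1/\rho)}.
\]
\end{lemma}

\begin{proof}
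We may assume that $y$ and $y'$ are not linked. They are then joined to $\partial B(x,1)$ by disjoint arcs of $K$. Together with a piece of the segment $[y,y']$, these arcs contain a crosscut of $B(x,1)$; let $W$ be one of its sides. Let $\chi(z)=\min\{1,\log\abs{z-x}/\log\rho\}$ in $B(x,1)$. By Green's formula,
\[
\Bigl\lvert\int_W\nabla u\cdot\nabla\chi\dd z\Bigr\rvert=\Bigl\lvert\int_{\partial W}v\dd\chi\Bigr\rvert=\abs{v(y)-v(y')}.
\]
We conclude by applying \eqref{eq_stable} to $\varphi=\chi\mathbf 1_W$.
\end{proof}

\begin{lemma}[Blow-up limits]\label{lem_blowup}
Let $(u_k,K_k)$ be stable pairs, $x_k\in K_k\cap B(0,1)$ and $r_k\to0$. Along a subsequence, the functions $r_k^{-1/2}(v_k(x_k+r_k\,\cdot)-v_k(x_k))$ converge locally uniformly to a function $v$, and the sets $r_k^{-1}(K_k-x_k)$ converge in local Hausdorff distance to a subset of $\{v=0\}$. Lemma \ref{lem_carleman} applies to $\abs v$, and $\Theta_v(0,r)\le1$ for all $r>0$.
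\end{lemma}

\begin{proof}
The convergence follows from \eqref{eq_holder}. By Lemma \ref{lem_flux}, $v$ vanishes on the limit set. This set meets every circle centered at $0$, and $v$ is harmonic outside it. By Lemma \ref{lem_carleman} and \eqref{eq_holder}, $\Theta_v(0,r)$ increases to a finite limit $a^2$ as $r\to\infty$. We may assume $a>0$.

By a diagonal argument, a blow-down limit of $v$ is again a limit of the above type, and it has $\Theta\equiv a^2$. By the equality case of Lemma \ref{lem_carleman}, we are reduced to $v=aV_1$. Keep the notation $(u_k,K_k)$ for the rescaled pairs, so that $\nabla u_k\rightharpoonup a\nabla U_1$ in $L^2_{\rm loc}$.

Let $\varphi(z)=\varphi_s(\sqrt z)$ and $\varphi^\pm(z_1,z_2)=\varphi(z_1,\pm\abs{z_2})$. These two functions belong to $H^1(\R^2)$ and agree on $(s^2,\infty)$. Let $\gamma_k\subset K_k$ be an arc from $0$ to $\partial B(0,2)$; it converges to $[-2,0]$. Let $W_k$ be the component of $B(0,2)\setminus(\gamma_k\cup[0,2])$ which contains $i$. The function equal to $\varphi^+$ in $W_k$ and to $\varphi^-$ elsewhere jumps only on $K_k\cup[0,s^2]$, and its gradient converges to $\nabla\varphi$ in $L^2$. We pass to the limit in \eqref{eq_stable} and change variables by $z=\zeta^2$. By \eqref{eq_irwin}, this gives $a^2s^2(1-Cs)\le s^2$. Letting $s\to0$ yields $a\le1$.
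\end{proof}

\begin{proposition}[Flat behind a tip]\label{prop_flat}
For all $\varepsilon>0$, there exists $r_\varepsilon>0$, depending on $\varepsilon$ and $m$, such that the following holds. If $x\in B(0,1)$ is a tip of a relative minimizer $(u,K)$ and $r\le r_\varepsilon$, then $K\cap B(x,r)$ lies within distance $\varepsilon r$ of a half-line starting from $x$.
\end{proposition}

\begin{proof}
Assume $v(x)=0$. We claim that for $r\le1/2$,
\begin{equation}\label{eq_almost}
\Theta(x,r)^{1/2}\ge1-Cm\bigl(\log(1/r)\bigr)^{-1/2}.
\end{equation}
Let $0=\rho_1<\dots<\rho_k<r$ be the distances from $x$ to the components of $K\cap\overline B(0,3)$ which meet $B(x,r)$, and set $\rho_{k+1}=r$. Let $q_l$ be the maximum of $\abs v$ on $K\cap B(x,\rho_{l+1})$. Then $q_1=0$, and $q_l^2\le4\pi\rho_l/\log(1/r)$ by Lemma \ref{lem_flux}. Lemma \ref{lem_carleman}, applied to $(\abs v-q_l)_+$ in $B(x,\rho_{l+1})$, gives
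\[
\Theta(x,\rho_{l+1})^{1/2}\ge\Theta(x,\rho_l)^{1/2}-C\bigl(\log(1/r)\bigr)^{-1/2},
\]
where $\Theta(x,0):=\lim_{\rho\to0}\Theta(x,\rho)=1$ by Theorem \ref{thm_static}. Since $k\le m$, this proves \eqref{eq_almost}.

Consider now any sequence of tips and any radii tending to $0$. By \eqref{eq_almost}, the limit given by Lemma \ref{lem_blowup} has $\Theta\equiv1$. It is thus a cracktip, and the rescaled cracks converge to a subset of a half-line.
\end{proof}

It follows that
\begin{equation}\label{eq_separated}
\text{two tips of $(u,K)$ in $B(0,1)$ are at distance at least $r_{1/100}/4$.}
\end{equation}
Indeed, let $x$ and $x'$ be tips at a smaller distance $d$. The proposition at $x$ shows that $K$ has a point close to $x+3(x'-x)$. Seen from $x'$, this point and $x$ lie in nearly opposite directions, which contradicts the proposition at $x'$.

When no other component comes near the tip, the flatness decays like a power.

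\begin{proposition}\label{prop_rate}
Let $x\in B(0,1)$ be a tip of $(u,K)$ and let $r\le1$. Assume that $K\cap B(x,r/4)$ lies in a single component of $K\cap B(x,r)$. Then for all $\rho\le r$, the set $K\cap B(x,\rho)$ lies within distance $C\rho(\rho/r)^{1/12}$ of the half-line $x-\R_+e(x)$.
\end{proposition}

\begin{proof}
We may assume $x=0$, $r=1$, $e(x)=1$ and $v(0)=0$. Write $B=B(0,1)$. Let $X$ be the component of $K\cap B$ containing $0$, and let $W$ be the component of $B\setminus K$ adjacent to $0$. As $K$ is anchored, $W$ is simply connected, and its boundary is locally connected. A conformal map $f\colon\HP\to W$ thus extends continuously to the boundary. Consider the maximal open arc of $\partial\HP\cup\{\infty\}$ which contains $f^{-1}(0)$ and is mapped into $B$, hence into $X$. Its complement has more than one point, since otherwise $v$ would vanish on $\partial W$ and therefore in $W$. We normalize $f$ so that this arc is $(-i,i)$ and $f(0)=0$.

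The image of the half-circle $\{\abs\zeta=1\}$ has its ends on $\partial B$ and separates $X$ from the other boundary values of $f$ in $B$. These values therefore lie outside $B(0,1/4)$. They have harmonic measure $1/2$ at $f(1)$, so $\abs{f(1)}\ge c$ by Beurling's projection theorem \cite{GM}.

Near $0$, the square root maps $W$ onto a domain whose boundary has a H\"older continuous tangent. By the Kellogg--Warschawski theorem \cite{Pom}, there is $\kappa>0$ such that $f'(\sigma)=2\kappa\sigma(1+o(1))$ as $\sigma\to0^+$. Set
\[
h(\sigma)=\log\frac{f'(\sigma)}{2\kappa\sigma},\qquad h(0^+)=0.
\]
Bieberbach's inequality for $z\mapsto f\bigl(\sigma\frac{1+z}{1-z}\bigr)$ reads $\abs{1+\sigma f''(\sigma)/f'(\sigma)}\le2$, that is,
\begin{equation}\label{eq_bieberbach}
\sigma\abs{h'(\sigma)}^2\le-4\Re h'(\sigma).
\end{equation}
In particular, $\Re h$ is non-increasing, $\abs{f'(\sigma)}\le2\kappa\sigma$, and $\kappa\ge\abs{f(1)}\ge c$.

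Stability gives an inequality in the other direction. The harmonic function $v\circ f$ is bounded by $C$ and vanishes on $(-i,i)$. By reflection, $(v+iu)\circ f$ extends holomorphically to $B(0,1)$, with derivative $a+O(\abs\zeta)$ in $B(0,1/2)$ for some real $a$. Theorem \ref{thm_static} shows that $a^2=2\kappa/\pi$. We apply \eqref{eq_stable} to $\varphi_s\circ f^{-1}$, extended by $0$ outside $W$. By \eqref{eq_irwin},
\[
\kappa s^2(1-Cs)\le\int_0^s\abs{f'(\sigma)}\dd\sigma\le\kappa s^2\Bigl(\frac14+\frac34e^{\Re h(s/2)}\Bigr).
\]
Thus $-\Re h(s)\le Cs$ for $s\le c$, and \eqref{eq_bieberbach} yields $\int_0^s\sigma\abs{h'}^2\dd\sigma\le Cs$. The Cauchy--Schwarz inequality on dyadic intervals gives $\abs{h(s)}\le C\sqrt s$, whence
\[
f(s)=\kappa s^2\bigl(1+O(\sqrt s)\bigr),\qquad\frac{sf'(s)}{f(s)}=2+O(\sqrt s).
\]
We apply Lemma \ref{lem_koebe} to $\zeta\mapsto f(s\zeta)/f(s)$. Since $f$ omits $K$, the set $K\cap B(0,\rho)$, where $\rho=\kappa s^2$, lies within distance $C\rho s^{1/6}\le C\rho^{13/12}$ of the negative axis. This covers all $\rho\le c$, and the statement is trivial for larger $\rho$.
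\end{proof}

\section{Fine estimates on new arcs}

In this section, $(u,K)$ is a minimizer relative to $H$, and all balls and squares are contained in $B(0,2)$. We use competitors which erase a part of $N$ and leave $H$ untouched. They are adaptations of those of the static theory \cite{Bonnet,David}.

\begin{lemma}[No parallel arcs]\label{lem_parallel}
There is a universal $\varepsilon_1>0$ such that the following holds. Assume that, in some orthonormal coordinates, $Q=(-\sigma,\sigma)^2$ and $K\cap Q\subset\{\abs{x_2}\le\varepsilon_1\sigma\}$. Then there are no arcs $\gamma_1\subset N$ and $\gamma_2\subset K$ which both cross $Q$ from left to right and satisfy $\H(\gamma_1\cap\gamma_2)=0$.
\end{lemma}

\begin{proof}
Assume that there are. We may take $\sigma=1$ and $v=0$ on $\gamma_2$. Let $\delta=\sqrt{\varepsilon_1}$. By \eqref{eq_holder}, $\abs v\le C\delta$ on the strip $\{\abs{x_2}\le\varepsilon_1\}$ and $\abs v\le C$ on $Q$. The maximum principle gives $\abs v\le C(\delta+\abs{x_2})$ for $\abs{x_1}\le3/4$. Hence $\abs{\nabla u}=\abs{\nabla v}\le C$ on the long sides of the rectangle $Q'=(-1/2,1/2)\times(-\delta,\delta)$.

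Set $w=u(x_1,\delta)$ in the component of $Q'\setminus\gamma_2$ adjacent to the upper side, $w=u(x_1,-\delta)$ in the rest of $Q'$, and $w=u$ elsewhere. In $\overline{Q'}$, this function jumps only on $\gamma_2$ and on the short sides. So \eqref{eq_min} gives $1\le\H(\gamma_1\cap Q')\le C\delta$, which is false for $\varepsilon_1$ small.
\end{proof}

\begin{lemma}[Exchange]\label{lem_exchange}
Assume that $v$ is constant on $K\cap B(y,2\sigma)$, and let $\gamma\subset B(y,\sigma)$ be a regular arc. Let $I$ be a segment, possibly empty, such that the ends of $\gamma$ are linked in $(K\setminus\gamma)\cup I$. Then
\[
\H(\gamma)\le\H(I)+C\sigma\,\omega(y,2\sigma).
\]
\end{lemma}

\begin{proof}
We may assume that $v=0$ on $K\cap B(y,2\sigma)$. Set $D=\sigma\omega(y,2\sigma)$. Choose a ball $B=B(y,\rho)$ with $3\sigma/2<\rho<2\sigma$ such that $\int_{\partial B}\abs{\nabla u}\dd\H\le C\sqrt D$.

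We claim that the oscillation of $u$ on each component $W$ of $B\setminus K$ is at most $C\sqrt D$. Let $\lambda\in u(W)$ be a regular value of $u$ in $B(y,2\sigma)\setminus K$. Along a component of $\{u=\lambda\}$, the function $v$ is strictly monotone. Follow such a curve from a point of $W$, in a direction where $\abs v$ increases. It cannot close up or approach $K$, so it reaches $\partial B\setminus K$. Thus $\lambda$ belongs to $u(\partial B\setminus K)$, which has measure at most $C\sqrt D$. This proves the claim.

Let $\bar u$ be equal, on each component $W$, to a constant chosen in $u(W)$. Let $\chi$ be a cut-off function with $\chi=0$ on $B(y,\sigma)$, $\chi=1$ near $\partial B$ and $\abs{\nabla\chi}\le C/\sigma$. Set $w=\bar u+\chi(u-\bar u)$ in $B$ and $w=u$ elsewhere. Then $J_w\subset K$ and $\int_B\abs{\nabla w}^2\le CD$. Moreover, $w$ has a constant jump across $\gamma$.

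Close $\gamma$ by an arc $\gamma'\subset((K\setminus\gamma)\cup I)\cap\overline B(0,3)$. The winding number of $\gamma\cup\gamma'$ is a piecewise constant $SBV$ function with compact support, which has a unit jump across $\gamma\setminus\gamma'$. Adding a suitable multiple of it to $w$, we obtain a competitor with the same gradient, whose jump set lies in $(K\setminus\gamma)\cup I$. We conclude by \eqref{eq_min}.
\end{proof}

\begin{corollary}[No loops]\label{cor_loops}
No Jordan curve contained in $K\cap\overline B(0,3)$ meets $N\cap B(0,2)$.
\end{corollary}

\begin{proof}
Such a curve would contain a regular arc. At $\H$-almost every point $y$ of this arc, $\omega(y,\sigma)\to0$ as $\sigma\to0$. For $\sigma$ small, $\gamma=K\cap B(y,\sigma)$ and $I=\emptyset$ contradict Lemma \ref{lem_exchange}.
\end{proof}

Let $O\subset B(0,2)$ be open and $z\in N\cap O$. Starting from $z$, we follow $N$ in two directions, choosing any branch at the triple junctions. Each half of the resulting arc is simple and has finite length. It therefore ends at a tip, at a point of $H$, or on $\partial O$. (If $z$ is a tip, one half is reduced to $z$.) We call this a \emph{complete arc} through $z$ in $O$. If both ends belong to $H$, we call it a \emph{bridge}. By Corollary \ref{cor_loops}, the ends of a bridge are not linked in $H$.

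\begin{lemma}[Regularity up to the old crack]\label{lem_arc}
There is a universal $\alpha_1\in(0,1)$ such that the following holds. Assume that $B(y,4\sigma)$ contains no tip, that all points of $H\cap B(y,4\sigma)$ are linked in $H$, and that all points of $K\cap B(y,4\sigma)$ are linked in $K$. Let $P\subset B(y,\sigma)$ be a regular arc, with unit tangent $\tau$.
\begin{enumerate}[label=(\roman*)]
\item In the arclength parametrization, $\abs{\tau(s)-\tau(s')}\le C(\abs{s-s'}/\sigma)^{\alpha_1}$.
\item If $P$ has length at least $\sigma$ and lies within distance $\beta\sigma$ of a line, then $\tau$ makes an angle at most $C\beta^{\alpha_1/2}$ with this line.
\item Let $y_0$ be an end of $P$, and let $X$ be the set of points linked to $y_0$ in $K\setminus P$. Then $\dist(z,X)\ge(1-o(1))\abs{z-y_0}$ as $z\to y_0$ along $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $v=0$ on $K\cap B(y,4\sigma)$. Let $z\in P$. A complete arc through $z$ in $B(y,4\sigma)$ has at least one end on the circle. If the other half ends on $H$, we continue it by an arc of $H$. So $z$ is joined to the circle by two essentially disjoint arcs of $K$, one of which lies in $N$. By Lemma \ref{lem_parallel}, for $s\le3\sigma$,
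\begin{equation}\label{eq_notthin}
\text{$K\cap B(z,s)$ is not within distance $\varepsilon_1s/4$ of a half-line starting from $z$.}
\end{equation}

We deduce that $\Theta(z,s/4)\le(1-c)\Theta(z,s)$. Otherwise, after rescaling and multiplying by constants, we find functions $v_k$ on $B(0,1)$ with $\Theta_{v_k}(0,1)=1$ and $\Theta_{v_k}(0,1/4)\to1$, which vanish on sets $K_k$ satisfying \eqref{eq_notthin} and are harmonic elsewhere. They are locally bounded because $\abs{v_k}$ is subharmonic. Lemma \ref{lem_carleman}, applied at the points of $K_k$, bounds $\abs{v_k}$ locally by a multiple of $\dist(\cdot,K_k)^{1/2}$. So a subsequence converges locally uniformly. The limit has $\Theta=1$ on $(1/4,1)$ and is therefore a cracktip. This contradicts \eqref{eq_notthin} at scale $1/2$.

As $\Theta(z,3\sigma)\le C$, iteration and Caccioppoli's inequality for $\abs v$ give
\[
\omega(z,s)\le C(s/\sigma)^{2\alpha_1}\qquad\text{for }z\in P,\ s\le\sigma.
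\]
Let $\gamma\subset P$ be a subarc of length $s\le\sigma/2$, and let $\bar\tau$ be the mean of $\tau$ on $\gamma$. Lemma \ref{lem_exchange}, with $I$ the chord of $\gamma$, gives $1-\abs{\bar\tau}\le C(s/\sigma)^{2\alpha_1}$. The mean of $\abs{\tau-\bar\tau}^2$ on $\gamma$ is $1-\abs{\bar\tau}^2$, so (i) follows from Campanato's criterion. For (ii), compare $\tau$ with the chord of a subarc of length $\sqrt\beta\,\sigma$. For (iii), apply Lemma \ref{lem_exchange} to the subarc from $y_0$ to $z$, with $I$ a shortest segment from $z$ to $X$.
\end{proof}

\section{Uniform regularity of tips}\label{section_tips}

We now consider a discrete evolution. The tips of $(u_j,K_j)$ are called the \emph{tips of step $j$}.

\begin{proposition}\label{prop_tips}
There exist universal constants $\alpha,c_0>0$ and a constant $\vartheta>0$, depending on $m$, such that the following holds. Let $x\in B(0,1)$ be a tip of step $i$ and let $r=r(x):=\vartheta(1-\abs x)$.
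\begin{enumerate}[label=(\alph*)]
\item The set $K_i\cap B(x,r/4)$ lies in a single component of $K_i\cap B(x,r)$.
\item The set $K_i\cap B(x,c_0r)$ is an arc from $\partial B(x,c_0r)$ to $x$. Its unit tangent, oriented towards $x$, satisfies almost everywhere
\[
\abs{\tau(z)-e(x)}\le C\bigl(\abs{z-x}/r\bigr)^\alpha\le1/100.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The small constant $c_0$ is fixed in Step 4. We then choose $\varepsilon$ small, depending on $c_0$ and $m$, and $\vartheta\le\min(1,r_\varepsilon,r_{1/100})/20$.

We argue by induction on $i$. Every tip $x'\in B(x,2r)$ has $r(x')\ge r/2$. So if $x'$ is a tip of a step $j<i$, then (b) describes $K_j$ in $B(x',\rho)$, where
\[
\rho:=c_0r/2.
\]

\emph{Step 1: a window behind the tip.}
By Proposition \ref{prop_flat}, there are coordinates $z=(z^1,z^2)$ centered at $x$ in which $K_i\cap B(x,10r)$ lies within distance $10\varepsilon r$ of the negative axis. Let $Q=(-r,r)^2$ and $\delta=C_1\varepsilon r$, where $C_1$ is a large universal constant. We require $(m+1)\delta\le\rho/100$. For a set $X$, write $X[a]=X\cap Q\cap\{z^1>a\}$. Let $p_j$ be the maximum of $z^1$ on $K_j\cap Q$, with $p_j=-r$ if this set is empty. As $K_j$ is anchored, each point of $K_j\cap Q$ is joined to the left side of $Q$ by an arc of $K_j\cap\overline Q$.

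We record four facts, valid for $j\le i$.
\begin{enumerate}[label=(F\arabic*)]
\item If two arcs of $K_j\cap Q$ are essentially disjoint and one lies in $N_j$, their projections on the first axis do not share an interval of length $\delta$.
\item Step $j$ has at most one tip $x'$ in $Q$, and then $p_j\le(x')^1+\delta$.
\item Let $z\in N_j[-r+\delta]$. A complete arc through $z$ in $Q$ either ends at the tip, or is a bridge with both ends in $K_{j-1}[z^1-\delta]$. In the latter case, step $j$ is merging.
\item Let $a\ge-r+\delta$ and assume that no bridge of step $j$ meets $\{z^1>a\}$. Then $N_j[a+\delta]$ is either empty, or contained in one component of $N_j[a]$. This component is an arc without triple junction which ends at the tip.
\end{enumerate}
Fact (F1) is Lemma \ref{lem_parallel}. The uniqueness in (F2) is \eqref{eq_separated}. Moreover, $K_j$ has a point at distance $5r$ from $x'$, and this point is near the negative axis. The half-line given by Proposition \ref{prop_flat} in $B(x',6r)$ thus points to the left, up to an angle $C\varepsilon$. This proves (F2).

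Consider now a complete arc through $z\in N_j[-r+\delta]$. If one half does not end at a tip, then it reaches the left side of $Q$, possibly after being continued by an arc of $K_{j-1}$. By (F1), the other half stays in $\{z'\,:\,(z')^1>z^1-\delta\}$. This proves (F3). Under the assumption of (F4), every complete arc through a point of $N_j[a]$ ends at the tip. At a triple junction, only one branch can lead to the tip, so $N_j[a]$ has no triple junction. If $z\in N_j[a+\delta]$, we have just seen that the half leading to the tip stays in $N_j[a]$. This proves (F4).

\emph{Step 2: the first tip in the window.}
Let $k\le i$ be the first step with a tip $x_k$ in $Q\cap\{z^1>-r/2\}$. Consider a step $j<k$. If it has a tip in $Q$, then $p_j\le-r/2+\delta$ by (F2). Otherwise, by (F3), we have $p_j\le p_{j-1}+\delta$ if it is merging, and $p_j\le\max(p_{j-1},-r+\delta)$ if it is not. By \eqref{eq_merging},
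\[
p_{k-1}\le b:=-r/2+(m+1)\delta.
\]
We claim that there are a number $a_k$ and an arc $A_k\subset K_k\cap B(x,r)$ ending at $x_k$ such that
\[
K_k[a_k]\subset A_k,\qquad-r/2-\rho\le a_k\le b+2\delta,\qquad x_k^1\ge a_k+\rho/2.
\]
If $x_k^1\ge b+2\delta+\rho/2$, we take $a_k=b+2\delta$. By (F3), no bridge meets $\{z^1>b+\delta\}$, and (F4) provides the arc $A_k\subset N_k$. In this case we also write $P_k=A_k$. Otherwise $x_k\ne x$, so $k<i$. We then take $a_k=x_k^1-\rho/2$ and $A_k=K_k\cap B(x_k,\rho)$, using (F2) and the induction hypothesis.

\emph{Step 3: each increment starts from the previous tip.}
For $k<j\le i$, set $a_j=a_{j-1}+2\delta$ if step $j$ is merging and $a_j=a_{j-1}$ otherwise. We show by induction on $j$ that $K_j[a_j]$ is contained in an arc $A_j\subset K_j\cap B(x,r)$, which ends at a tip $x_j$ of some step $\le j$, and that $p_j\le x_j^1+\delta$. Note that
\begin{equation}\label{eq_margin}
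p_{j-1}\ge x_k^1\ge a_j+\rho/2-2m\delta\ge a_j+\rho/3.
\end{equation}

The ends of a bridge of step $j$ cannot both lie on $A_{j-1}$. By (F3), no bridge meets $\{z^1>a_j-\delta\}$, so (F4) applies with $a=a_j-\delta$. If $N_j[a_j]$ is empty, we keep $A_j=A_{j-1}$ and $x_j=x_{j-1}$. Otherwise, it lies in an arc $P_j$ which ends at the tip $x_j$ of step $j$. We have $x_j^1\ge p_{j-1}-\delta$ by (F2), so $P_j\subset\{z^1\ge p_{j-1}-2\delta\}$ by (F1). In view of \eqref{eq_margin}, the other end $y$ of $P_j$ belongs to $K_{j-1}$, and $\abs{y-x_{j-1}}\le3\delta$.

We must show that $y=x_{j-1}$. The ball $B(x_{j-1},\rho/4)$ lies in $\{z^1>a_j\}$, so the crack has not changed there between the creation of $x_{j-1}$ and step $j-1$. By the induction hypothesis on $i$, the part of $K_{j-1}$ in this ball is a graph ending at $x_{j-1}$, with tangent within $1/100$ of $e(x_{j-1})$.

Let $\sigma=c_0\abs{x_j-y}/200\le\rho/50$. In $B(y,4\sigma)$, we have $K_{j-1}\subset A_{j-1}$ and $K_j\subset A_{j-1}\cup P_j$, so Lemma \ref{lem_arc} applies. By Proposition \ref{prop_flat} at $x_j$, the set $K_j\cap B(y,\sigma)$ lies within distance $C\varepsilon\sigma/c_0$ of a line. If $\varepsilon$ is small, this line makes an angle at most $1/50$ with $e(x_{j-1})$. By Lemma \ref{lem_arc}(ii), $P_j$ leaves $y$ in a direction within $1/20$ of $\pm e(x_{j-1})$. Lemma \ref{lem_arc}(iii) shows that the graph does not extend from $y$ on that side. Hence
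\begin{equation}\label{eq_forward}
\text{$y=x_{j-1}$, and $P_j$ leaves this point in a direction within $1/20$ of $e(x_{j-1})$.}
\end{equation}
We set $A_j=A_{j-1}\cup P_j$. This completes the induction on $j$. Since $a_i<-r/4$, we have proved (a).

\emph{Step 4: the tangent.}
Let $z\in K_i\cap B(x,c_0r)$ be distinct from the points $x_j$. Then $z\in P_j$ for some $j$. Set $d=\max(\abs{z-x_j},\abs{x-x_j})$; by (F2), $d\le3c_0r$. Property (a) holds at $x$ and at $x_j$, so Proposition \ref{prop_rate} applies at both points. Let $\beta=(d/r)^{1/12}$.

The set $K_j$ has a point at distance $10d$ from $x_j$. This point is within $C\beta d$ of both half-lines $x-\R_+e(x)$ and $x_j-\R_+e(x_j)$, and $x_j$ is within $C\beta d$ of the first one. Therefore $\abs{e(x_j)-e(x)}\le C\beta$. It follows that
\[
(x-z)\cdot e(x)\ge\abs{x-x_j}+\abs{x_j-z}-C\beta d\ge d/2
\]
if $c_0$ is small. Next, we apply Lemma \ref{lem_arc}(ii) to $(u_j,K_j)$ in $B(z,4\sigma)$, with $\sigma=\abs{z-x_j}/5$. The tangent line at $z$ makes an angle at most $C\beta^{\alpha_1/2}$ with $e(x_j)$. With $\alpha=\alpha_1/24$, we obtain
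\[
\min_\pm\abs{\tau(z)\pm e(x)}\le C\bigl(\abs{z-x}/r\bigr)^\alpha.
\]
The constant $C$ does not depend on $c_0$, and we fix $c_0$ so that $Cc_0^\alpha\le1/100$.

By \eqref{eq_forward}, the sign is constant along each subarc of $A_i$ contained in $B(x,c_0r)$. By Proposition \ref{prop_rate}, the arc $A_i$ can enter or leave this ball only near the point $x-c_0re(x)$. Once it has entered, it moves in a direction close to $e(x)$, so it stays in the ball until it reaches $x$. This proves (b).
\end{proof}

\section{The time-continuous limit}

Let $(u,\Gamma)$ be an approximable evolution, and let $K_n(t)$ be the closed discrete cracks. We fix a point of $\Omega$ and use the coordinates introduced after Corollary \ref{cor_anchored}, so that this point is the origin. We can take $m=\lceil L_0/R\rceil$ for all $n$.

\medskip\noindent{\bf Convergence.}
For $s<t$, we have
\begin{equation}\label{eq_cont}
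\norm{\nabla u(t)-\nabla u(s)}_{L^2}\le\H(\Gamma(t)\setminus\Gamma(s))^{1/2}+\norm{\nabla g(t)-\nabla g(s)}_{L^2}.
\end{equation}
Indeed, let $Y_t\subset L^2(\Omega;\R^2)$ be the closure of the gradients of the functions which vanish outside $\Omega$ and jump only on $\Gamma(t)$. Then $\nabla u(t)$ is the projection of $\nabla g(t)$ on $Y_t^\perp$, and $Y_s\subset Y_t$. By stability at time $s$, the projection of $\nabla u(s)$ on $Y_t$ has squared norm at most $\H(\Gamma(t)\setminus\Gamma(s))$. This proves \eqref{eq_cont}, and the same estimate holds between discrete times. Using also the monotonicity of the cracks, we see that \eqref{eq_approx} holds with $(u_n(t_n),\Gamma_n(t_n))$ on the left, whenever $t_n\to t\in(0,T)$ and $t$ is not a jump time.

An anchored set has length at least $s$ in every ball $B(y,s)\subset B(0,3)$ centered on it. This bound passes to weak limits of the length measures, and it implies that their supports converge in local Hausdorff distance. Since the origin was an arbitrary point of $\Omega$, we get $K_n(t_n)\to K(t)$ in the situation above. Likewise, for all $t$, the sets $K(s)$ converge to $K(t)$ as $s\downarrow t$ and to $K(t-)$ as $s\uparrow t$. All these sets are anchored. The measure $\H|_{\Gamma(t\pm)}$ has density zero at $\H$-almost every point outside $\Gamma(t\pm)$, so the lower bound shows that, up to negligible sets,
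\[
K(t)=\Gamma(t+)\cap\Omega\qquad\text{and}\qquad K(t-)=\Gamma(t-)\cap\Omega.
\]

\medskip\noindent{\bf Continuous growth.}
Set $r_0=c_0\vartheta/2$. We say that $x$ is a \emph{regular end} of a closed set if this set has the form \eqref{eq_graph} in $B(x,r_0)$, with tangent within $1/100$ of the first axis. By Proposition \ref{prop_tips}, every discrete tip in $B(0,1/2)$ is a regular end of the crack of its step. By the Arzel\`a--Ascoli theorem, the property is preserved when the points and the sets converge.

We say that the crack grows \emph{just before} $t$ if $K(t-\eta)$ and $K(t-)$ differ in $B(0,\eta)$ for all small $\eta$. It grows \emph{just after} $t$ if $K(t)$ and $K(t+\eta)$ differ in $B(0,\eta)$ for all small $\eta$.

\begin{lemma}\label{lem_growth}
If the crack grows just before $t$, then $0$ is a regular end of $K(t-)$. If it grows just after $t$, then $0$ is a regular end of $K(t)$, and for all $s>t$ close to $t$, the set $K(s)$ is near $0$ a Lipschitz graph through $0$ whose tangent has a limit at $0$. In both cases, $(0,t)$ is a limit of discrete tips and of their times, along a subsequence $n\to\infty$.
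\end{lemma}

\begin{proof}
Fix a small $\eta>0$. On the relevant side of $t$, the monotone family $K(s)\cap B(0,\eta)$ is not constant near $t$. So we can find $m+1$ disjoint intervals $[t',t'']$ on this side, within $\eta$ of $t$ and not containing $t$, such that $t'$ and $t''$ are not jump times, $K(t')$ and $K(t'')$ differ in $B(0,\eta)$, and $\H(\Gamma(t'')\setminus\Gamma(t'))<\eta$.

For $n$ large, each interval contains a step $j$ such that $N_j$ meets $B(0,\eta)$ and has length less than $\eta$. A complete arc through a point of $N_j\cap B(0,\eta)$ stays in $B(0,2\eta)$. Either it ends at a tip, or the step is merging. By \eqref{eq_merging}, at least one of the intervals contains a step with a tip in $B(0,2\eta)$. This proves the last assertion. Letting $n\to\infty$ along a subsequence, we find one interval $[t'_\eta,t''_\eta]$ and a closed set $K_\eta$ such that
\[
K(t'_\eta)\subset K_\eta\subset K(t''_\eta),\qquad\text{and $K_\eta$ has a regular end $x_\eta\in\overline B(0,2\eta)$.}
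\]
As $\eta\to0$, the sets $K_\eta$ converge to $K(t-)$ in the first case and to $K(t)$ in the second. So $0$ is a regular end of this set.

In the second case, $K_\eta$ contains $K(t)$ and differs from it in every neighborhood of $0$. Thus $0$ is an interior point of the graph $K_\eta\cap B(x_\eta,r_0)$. Fix $\eta$ and $s\in(t,t'_\eta)$. For $\eta'$ small, $K_{\eta'}\subset K(s)\subset K_\eta$, so the three sets coincide near $0$. By \eqref{eq_graph} for $K_{\eta'}$, the tangent oscillates by at most $C(\eta'/r_0)^\alpha$ in a neighborhood of $0$. As $\eta'$ is arbitrary, it has a limit at $0$.
\end{proof}

\noindent{\bf Jumps.}
We say that a closed set is \emph{good} if, near $0$, it is either empty or a finite union of Lipschitz graphs starting from $0$, whose tangents have limits at $0$ making mutual angles of at least $\pi/2$. There are then at most four graphs.

\begin{lemma}\label{lem_jump}
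If $K(t-)$ is good, then $K(t)$ is good.
\end{lemma}

\begin{proof}
Write $H=K(t-)$, $K=K(t)$ and $N=K\setminus H$. By Ambrosio's compactness theorem \cite{AFP}, the functions $u(s)$ have a limit point $u^+\in\mathcal A(t)$ as $s\downarrow t$, which jumps only on $\Gamma(t+)$. Given $w\in\mathcal A(t)$, we test the stability at a time $s<t$ with $w+g(s)-g(t)$, and let $s\uparrow t$. Since $E$ is continuous,
\[
\int_\Omega\abs{\nabla u^+}^2\dd x+\H(\Gamma(t+))\le E(t)\le\int_\Omega\abs{\nabla w}^2\dd x+\H(\Gamma(t-)\cup J_w).
\]
For $t=0$, the second inequality is part of the definition. Hence $(u^+,K)$ is a minimizer relative to $H$. If $0\notin H$, we conclude by Theorem \ref{thm_static}.

Assume $0\in H$. Only finitely many components of $H\cap\overline B(0,3)$ and of $K\cap\overline B(0,3)$ meet $B(0,2)$, and the tips satisfy \eqref{eq_separated}. So there is a ball $B=B(0,4\sigma)$ such that the assumptions of Lemma \ref{lem_arc} hold in a slightly larger ball, and $K\cap\partial B$ is finite. By Corollary \ref{cor_loops}, each component of $N\cap B$ is a tree with at most one end on $H$. All its other ends are among the finitely many points of $N\cap\partial B$. Therefore $N\cap B$ consists of finitely many regular arcs and triple junctions.

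Near $0$, the set $K$ is thus the union of $H$ and of finitely many regular arcs ending at $0$. They are $C^{1,\alpha_1}$ up to $0$ by Lemma \ref{lem_arc}(i). By Lemma \ref{lem_arc}(iii), each of them makes an angle of at least $\pi/2$ with every other arc of $K$ starting from $0$.
\end{proof}

We can now prove the main results.

\begin{proof}[Proof of Theorem \ref{thm_structure}]
Let $t_*\in[0,T]$ be the largest time such that $K(s)$ is good for all $s<t_*$, and assume $t_*<T$. Near $0$, the set $K(t_*-)$ is empty, or coincides with an earlier $K(s)$, or has a regular end at $0$ by Lemma \ref{lem_growth}. So it is good, and $K(t_*)$ is good by Lemma \ref{lem_jump}. For $s>t_*$ close to $t_*$, the set $K(s)$ either coincides with $K(t_*)$ near $0$, or is described by Lemma \ref{lem_growth}. It is good in both cases, which contradicts the choice of $t_*$.

Assume now that for all $s\le t$, the origin is not in the closure of $K(s)\setminus K(s-)$. The same argument on $[0,t]$ then does not need Lemma \ref{lem_jump}. It produces only the two configurations of Lemma \ref{lem_growth}, namely one arc or two opposite arcs.
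\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_griffith}]
Take $x=0$. The pair $(u(t),K(t))$ is stable, and we normalize its conjugate by $v(0)=0$. All points of $K(t)$ close to $0$ are linked to $0$, so $v$ vanishes at these points. By Lemma \ref{lem_carleman}, $\Theta(0,r)$ has a limit $G$ as $r\to0$. By Lemma \ref{lem_blowup}, $G\le1$, and every blow-up limit of $v$ is of the form $\pm\sqrt G\,V_e$. Near $0$, the function $v$ is harmonic where it does not vanish, so $\Delta(v^2)=2\abs{\nabla v}^2$ in the sense of distributions. The energy measures therefore converge along blow-up sequences, and $\omega(0,r)\to G$.

If the crack grows at $(0,t)$, it grows just before or just after $t$. Lemma \ref{lem_growth} gives \eqref{eq_graph}, and provides discrete tips $x_n\to0$ at times $t_n\to t$. Their conjugates are constant on the crack in $B(x_n,r_0)$. By Theorem \ref{thm_static} and Lemma \ref{lem_carleman}, they satisfy $\Theta(x_n,r)\ge1$ for $r<r_0$. As $\nabla u_n(t_n)\to\nabla u(t)$, these conjugates converge uniformly to $v$ up to constants, by \eqref{eq_holder}. Hence $\Theta(0,r)\ge1$ and $G=1$.
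\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_paths}]
By Theorem \ref{thm_structure}, the set $K(t_2)\setminus K(t_1)$ is locally a Lipschitz graph, possibly with an endpoint. For $z$ in this set, let $t(z)\in(t_1,t_2]$ be the first time such that $z\in K(t(z))$. The crack grows at $(z,t(z))$; let $e(z)$ be the direction of the first axis in \eqref{eq_graph}. It is tangent to the graph at $z$. If $z$ and $z'$ are close and $t(z')\le t(z)$, the estimates \eqref{eq_graph} at $z$ and at $z'$ both apply to the arc just behind $z'$. This gives $\abs{e(z)-e(z')}\le C(\abs{z-z'}/r_0)^\alpha$.
\end{proof}

\appendix
\section{Appendix}

The first lemma is Carleman's classical inequality; see \cite{GM}. The second is a stability statement for Koebe's one-quarter theorem. We include the short proofs.

\begin{lemma}\label{lem_carleman}
Let $p\ge0$ be continuous and subharmonic in $B(0,R)$, and assume that $p$ has a zero on every circle $\partial B(0,r)$, $0<r<R$. Then $r\mapsto\frac1{2r}\int_0^{2\pi}p(re^{i\theta})^2\dd\theta$ is non-decreasing. If it equals a constant $a^2$ on an interval $(R_1,R)$, then $p=\abs aV_e$ for some unit vector $e$.
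\end{lemma}

\begin{proof}
Let $s=\log r$ and $y(s)=(\int_0^{2\pi}p^2\dd\theta)^{1/2}$, which is non-decreasing. We have $\Delta(p^2)\ge2\abs{\nabla p}^2$. On the interval where $y>0$, the inequalities of Cauchy--Schwarz and Wirtinger give, in the sense of distributions,
\[
\tfrac12(y^2)''\ge\int_0^{2\pi}\bigl((\partial_sp)^2+(\partial_\theta p)^2\bigr)\dd\theta\ge(y')^2+\tfrac14y^2.
\]
Thus $y''\ge y/4$, and $e^{s/2}(y'-y/2)$ is non-decreasing. Its limit at the left end of the interval is nonnegative, because $y'\ge0$ and $e^{s/2}y\to0$ there. So $y'\ge y/2$, which is the first assertion.

If $y'=y/2>0$ near $\log R$, then $y'=y/2$ for all $s$, and both inequalities above are equalities. Hence $\partial_sp=p/2$, and on each circle $p$ is a multiple of $\abs{\cos((\theta-\theta_0)/2)}$.
\end{proof}

\begin{lemma}\label{lem_koebe}
Let $f\colon\HP\to\C\setminus\{0\}$ be univalent, with $f(1)=1$ and $\abs{f'(1)-2}\le\delta$. Then every point of $\overline B(0,2)\setminus f(\HP)$ is within distance $C\delta^{1/3}$ of $(-\infty,0]$.
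\end{lemma}

\begin{proof}
We may assume that $\delta>0$ is small. The function
\[
k(z)=\frac1{2f'(1)}\Bigl(f\Bigl(\frac{1+z}{1-z}\Bigr)-1\Bigr)=z+a_2z^2+\cdots
\]
is univalent in the unit disk and omits $-1/(2f'(1))$. Hence $\abs{a_2}\le2$ and $\abs{a_2-2f'(1)}\le2$; see \cite{Pom}. It follows that $\Re a_2\ge2-2\delta$ and $\abs{a_2-2}\le C\sqrt\delta$. The area theorem, applied to
\[
k(z^{-2})^{-1/2}=z-\frac{a_2}{2z}+\sum_{n\ge3}b_nz^{-n},\qquad\abs z>1,
\]
gives $\sum_{n\ge3}n\abs{b_n}^2\le2\delta$. On the circle $\abs z=1+\sqrt\delta$, this function therefore differs from $z-1/z$ by at most $C(\delta\log(1/\delta))^{1/2}\le C\delta^{1/3}$. The values that it omits are enclosed by the image of this circle, so they lie within $C\delta^{1/3}$ of $[-2i,2i]$.

If $f$ omits $p$, we deduce that $2f'(1)/(p-1)$ is within $C\delta^{1/3}$ of $[-4,0]$. When $\abs p\le2$, this number has modulus at least $1$, and the result follows by inversion.
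\end{proof}

\end{document}
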